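\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hmargin=32mm,vmargin=30mm]{geometry}
\usepackage[colorlinks]{hyperref}

\title[Intermediate growth without a discrete model]{A locally compact group of intermediate growth that is not quasi-isometric to any discrete group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Nb}{\mathbb{N}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Gr}{\mathfrak{G}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Full}{\mathrm{F}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\rist}{\mathrm{rist}}
\newcommand{\inv}{^{-1}}
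\newcommand{\grp}[1]{\langle #1\rangle}
\newcommand{\defbold}{\textbf}

\begin{document}

\begin{abstract}
We construct a compactly generated totally disconnected locally compact group of intermediate growth that is not quasi-isometric to any finitely generated group, answering a question of Cornulier. Thus Trofimov's theorem that vertex-transitive graphs of polynomial growth are quasi-isometric to Cayley graphs does not extend to subexponential growth. The group has a locally decomposable compact open subgroup. Its Cayley--Abels graph contains loops that can be contracted using discs of a fixed size, but only by travelling further than any Cayley graph allows.

We also show that every compactly generated totally disconnected locally compact group is a quasi-retract of the simple derived group of a locally compact piecewise full group. Consequently there is a compactly generated, one-ended, simple locally compact group that is not quasi-isometric to any finitely generated group.
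\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

\begin{defn}
Let $G$ be a totally disconnected locally compact (t.d.l.c.) group. A \defbold{Cayley--Abels graph} for $G$ is a connected locally finite graph on which $G$ acts vertex-transitively with compact open stabilisers. Such a graph has \defbold{subexponential growth} if its balls satisfy $|B(r)|^{1/r}\to1$, and \defbold{intermediate growth} if in addition $|B(r)|$ is not bounded by a polynomial.
\end{defn}

Every compactly generated t.d.l.c.\ group has a Cayley--Abels graph, unique up to quasi-isometry, and we apply geometric terms to the group through its graph. Conversely, a connected locally finite vertex-transitive graph is a Cayley--Abels graph for its automorphism group.

Woess asked whether every such graph is quasi-isometric to a Cayley graph (see \cite{Woess}). Diestel and Leader \cite{DL} proposed counterexamples, and Eskin, Fisher and Whyte \cite{EFW} proved that they are indeed counterexamples. These graphs are not unimodular, and Deng \cite{Deng} has recently shown that no locally compact group quasi-isometric to one of them is unimodular. In particular they have exponential growth.

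For graphs of slow growth, the evidence has pointed the other way. Trofimov \cite{Trofimov} proved that a compactly generated t.d.l.c.\ group of polynomial growth has a compact open normal subgroup, so that it is quasi-isometric to a discrete group. He conjectured that a compact open normal subgroup also exists under subexponential growth. Cornulier \cite{Cornulier} disproved the conjecture, but his example has a cocompact lattice. He then asked (\cite[\S5]{Cornulier}) whether a compactly generated t.d.l.c.\ group of subexponential growth can fail to be commable, or even quasi-isometric, to every discrete group. The main purpose of this article is to show that it can.

We use results from the work of Garrido and Reid \cite{GR} on locally compact piecewise full groups. They observe that when a compact group of homeomorphisms splits as a product over the pieces of a space, its topology extends to a much larger group, whose elements can be specified separately on each piece. They use this to build compactly generated simple groups. We use it first to put a topology on our group, and afterwards to pass from the resulting group to a simple one.

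\subsection{Overall strategy}

There are two difficulties to overcome.
\begin{itemize}
\item The argument of \cite{EFW} rests on a description of all quasi-isometries of the graph. We have no such description for graphs of intermediate growth, so we need a softer obstruction.
\item The configurations that produce our obstruction resemble lamplighter groups, which have exponential growth.
\end{itemize}

The obstruction comes from the fact that there are only finitely many group presentations of a given size. Hence, if a loop of length $\ell$ in a Cayley graph of bounded degree can be contracted using discs of size $R$, then this can be done within a distance that depends only on $\ell$, $R$ and the degree. Vertex-transitive graphs obey no such bound. We let a compact group act by independent sign changes on the summands of a vector space over $\Fb_3$. Two operators that commute up to sign changes look, in the Cayley--Abels graph, as if they commute. We arrange that they anticommute on one remote summand, and that this single sign forces a certain loop to be contractible. The distance to the summand is a free parameter.

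Each such configuration will be finite. To deal with the second difficulty, we place infinitely many of them along an orbit of the first Grigorchuk group, following Bartholdi and Erschler \cite{BE2}. The generators of each configuration are spread so far apart that its growth is invisible at all scales considered earlier.

Some other ideas are borrowed. De la Salle and Tessera \cite{dlST} stored uncountably much information in vertex-transitive graphs by using central extensions of a subgroup of a direct product; their examples are all quasi-isometric to one Cayley graph. The subgroup that plays this role here is a fibre product in the style of Mihailova \cite{Mihailova}. The use of an auxiliary generator to derive infinitely many commutation relations goes back to Baumslag \cite{Baumslag}.

\subsection{Main results}

A graph $\mc X$ is a \defbold{$C$-quasi-retract} of a graph $\mc Y$ if there are $C$-Lipschitz maps $f:V\mc X\to V\mc Y$ and $g:V\mc Y\to V\mc X$ with $d(gf(v),v)\le C$ for all $v$. It is a \defbold{quasi-retract} if this holds for some $C$. This relation is transitive, and is implied by quasi-isometry.

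\begin{thm}[See Section~\ref{sec:assembly}]\label{thm:main}
There is a compactly generated t.d.l.c.\ group $G$ of intermediate growth that is not a quasi-retract of any finitely generated group. In particular, there is a connected locally finite vertex-transitive graph of intermediate growth that is not quasi-isometric to any Cayley graph.
\end{thm}

Commable groups are quasi-isometric, so $G$ is also not commable to any discrete group.

The conclusion about quasi-retracts allows us to transfer the example to other classes of groups. Belk and Zaremsky \cite{BZ} showed that every finitely generated group is a quasi-retract of a finitely generated simple group. The results of \cite{GR} lead to a non-discrete counterpart.

\begin{thm}[See Section~\ref{sec:simple}]\label{thm:simple}
Every compactly generated t.d.l.c.\ group is a quasi-retract of a t.d.l.c.\ group $A$ that is non-discrete, compactly generated, abstractly simple and one-ended. One can take $A$ to be the derived group of a piecewise full group of homeomorphisms of the Cantor space.
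\end{thm}

Giersbach \cite{Giersbach} has obtained $2^{\aleph_0}$ quasi-isometry classes of compactly generated simple t.d.l.c.\ groups, which can be chosen to have no lattices. Combining our two theorems gives a stronger separation from discrete groups.

\begin{cor}
There is a compactly generated, one-ended, abstractly simple t.d.l.c.\ group that is not quasi-isometric to any finitely generated group.
\end{cor}

\subsection{Structure of the article}

Section~\ref{sec:loops} establishes the obstruction. In Section~\ref{sec:signs} we associate a t.d.l.c.\ group to a vector space with sign changes, and give tools for studying loops in its Cayley--Abels graph. The finite configurations are described in Section~\ref{sec:finite} and assembled in Section~\ref{sec:assembly}, where Theorem~\ref{thm:main} is proved. Section~\ref{sec:simple} proves Theorem~\ref{thm:simple} and can be read independently. Two open questions are collected in Section~\ref{sec:questions}.

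Groups act on the left, $[g,h]=ghg\inv h\inv$, and $\Fr(S)$ is the free group on $S$. Words over $S$ may contain inverses of letters.

\section{Loops in quasi-retracts of Cayley graphs}\label{sec:loops}

In this section we show that contractible loops in a quasi-retract of a Cayley graph can be filled within a universally bounded distance. The argument is a variant of the proof that Dehn functions behave well under quasi-retractions (compare \cite{Alonso}), but we do not assume finite presentability.

\begin{defn}
An \defbold{$R$-loop} in a graph is a closed edge path of length at most $R$. A loop is \defbold{$R$-contractible} if it is null-homotopic in the complex obtained by attaching a disc along every $R$-loop. A loop based at $o$ is \defbold{$(R,\rho)$-fillable} if, as a $1$-cycle, it is an integer combination of $R$-loops based at vertices within distance $\rho$ of $o$.
\end{defn}

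\begin{prop}\label{prop:obstruction}
For all positive integers $C,R,\ell$ there is a number $\rho(C,R,\ell)$ with the following property. Let $\mc X$ be a $C$-quasi-retract of the Cayley graph of a group with at most $C$ generators. Then every $R$-contractible loop in $\mc X$ of length at most $\ell$ is $(4C^2R,\rho(C,R,\ell))$-fillable.
\end{prop}

\begin{proof}
Let $\mc Y$ be the Cayley graph and $T$ the generating set, and let $f,g$ be the given maps. Extend $f$ and $g$ to paths by choosing a geodesic for the image of each edge. Let $\lambda$ be an $R$-contractible loop at $o$ of length at most $\ell$. Then $f(\lambda)$ is $CR$-contractible. So its label $\omega$, a word of length at most $C\ell$, lies in the normal closure in $\Fr(T)$ of the set $\mc R$ of relations of length at most $CR$.

Up to renaming the generators, there are only finitely many possible triples $(T,\mc R,\omega)$. Hence there is $M$, depending only on $C,R,\ell$, such that $\omega$ is a product of conjugates of elements of $\mc R$ by words of length at most $M$. Thus $f(\lambda)$ is $(CR,M)$-fillable, and $gf(\lambda)$ is a combination of $C^2R$-loops based within distance $CM+C$ of $o$.

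Finally, join each vertex $v$ of $\lambda$ to $gf(v)$ by a geodesic. This expresses $\lambda-gf(\lambda)$ as a sum of loops of length at most $C^2+2C+1\le4C^2R$, based on $\lambda$. We can therefore take $\rho(C,R,\ell)=CM+C+\ell$.
\end{proof}

\section{Locally decomposable groups of sign changes}\label{sec:signs}

\subsection{Extending the topology}

Let $Y$ be a compact zero-dimensional space. Given $U\le\Homeo(Y)$ and $Z\subseteq Y$, write $\rist_U(Z)$ for the group of elements of $U$ that fix $Y\setminus Z$ pointwise. A topological group $U\le\Homeo(Y)$ is \defbold{locally decomposable} if, for each clopen partition $\mc P$ of $Y$, the subgroup $\prod_{Z\in\mc P}\rist_U(Z)$ is open and has the product topology. The \defbold{piecewise full group} $\Full(U)$ consists of the homeomorphisms that agree near each point with some element of $U$.

\begin{thm}[{\cite[Corollary~2.17]{GR}}]\label{thm:GR_extend}
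Let $U\le\Homeo(Y)$ be compact and locally decomposable. Then the commensurator of $U$ in $\Homeo(Y)$ is its own piecewise full group, and has a group topology in which $U$ is a compact open subgroup.
\end{thm}

We apply this in the following situation.

\begin{defn}
A \defbold{block space} is a countable vector space $Q$ over $\Fb_3$ with a decomposition $Q=\bigoplus_{w\in W}Q_w$ into non-zero subspaces, called \defbold{blocks}. A \defbold{sign change} is a linear map that acts on each block as $1$ or $-1$. A \defbold{marking} of $Q$ by a finite set $\Sigma$ consists of a linear action of $\Fr(\Sigma)$ on $Q$ that permutes the blocks, such that no letter acts as a sign change, together with a non-zero vector $q$ in one of the blocks, called the \defbold{base block}.
\end{defn}

For the rest of this section, fix a marked block space with $W$ infinite. The sign changes form a profinite group $K=\{\pm1\}^W$, normalised by the image $\Gamma$ of $\Fr(\Sigma)$. We identify vectors with translations, and define subgroups of $Q\rtimes K\Gamma$ by
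\[
\Lambda=\grp{q,\Gamma},\qquad G=\grp{K,\Lambda}.
\]
The group $Q\rtimes K\Gamma$ acts faithfully on the disjoint union of the blocks, with a vector translating each block by its component in that block. Hence it acts on the one-point compactification $Y$ of this discrete set. Every clopen partition of $Y$ has one cofinite part, whose rigid stabiliser in $K$ is open, and the other parts have finite rigid stabilisers. So $K$ is locally decomposable. The translation $q$ is supported on one block, so it centralises a subgroup of index $2$ in $K$. By Theorem~\ref{thm:GR_extend}, $G$ is a t.d.l.c.\ group with $K$ compact and open.

Put $\hat\Sigma=(\Sigma\cup\{q\})^{\pm1}$. Conjugation by an element of $K$ fixes or inverts $q$, so $K\hat\Sigma=\hat\Sigma K$ and $G=\Lambda K$. Let $\mc X$ be the Cayley--Abels graph with vertex set $G/K$ and base vertex $o=K$, in which the neighbours of $gK$ are the cosets $g\sigma K$ for $\sigma\in\hat\Sigma$.

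A word $\omega$ over $\Sigma\cup\{q\}$ traces a path starting at $o$. Given $g\in\Lambda$, every path starting at $go$ is the $g$-translate of such a path. The value of $\omega$ in $\Lambda$ has a linear part $\gamma(\omega)$ and a translation part
\[
u(\omega)=\sum_i\eta_i\gamma_iq.
\]
Here the sum runs over the occurrences $q^{\eta_i}$ of $q^{\pm1}$ in $\omega$, and $\gamma_i$ is the linear part of the preceding prefix. The path of $\omega$ is closed if and only if $u(\omega)=0$ and $\gamma(\omega)\in K$.

\subsection{Two lemmas on loops}

The first lemma will show that certain loops are hard to fill.

\begin{lem}\label{lem:cochain}
Let $\tilde q$ be any vector in the base block, and put $\tilde u(\omega)=\sum_i\eta_i\gamma_i\tilde q$. There is an additive map $\Phi$ from the $1$-chains of $\mc X$ to $Q$ that takes the value $\gamma(g)\tilde u(\omega)$ on the $g$-translate of the path of $\omega$, for all $g\in\Lambda$ and all words $\omega$.
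\end{lem}

\begin{proof}
Give the oriented edge from $gK$ to $gq^\eta K$ the value $\eta\gamma(g)\tilde q$, and give all other edges the value $0$. The translation part of $g$ depends only on $gK$, and it changes exactly along the edges of the first kind. If $g$ is replaced by $gk$, where $k\in K$ acts on the base block as $\zeta=\pm1$, then both $\eta$ and $\gamma(g)\tilde q$ are multiplied by $\zeta$. So the values are well defined. Reversing an edge negates its value, and the formula follows.
\end{proof}

The second lemma will show that the same loops are contractible. Fix $R$. Let $\Theta_R$ be the set of elements of $\Fr(\Sigma\cup\{q\})$ that are trivial in $\Lambda$ and trace $R$-contractible loops. Since $\Lambda$ acts on $\mc X$ by automorphisms, $\Theta_R$ is a normal subgroup. Write $\Lambda_R$ for the quotient by $\Theta_R$. Every relation of $\Lambda$ of length at most $R$ holds in $\Lambda_R$.

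\begin{lem}\label{lem:cover}
Let $N_R$ be the set of elements of $\Fr(\Sigma)$ that act as sign changes and trace $R$-contractible loops.
\begin{enumerate}[(i)]
\item $N_R$ is a normal subgroup of $\Fr(\Sigma)$.
\item Let $r\in N_R$ and $g\in\Fr(\Sigma)$, and suppose that $r$ multiplies the vector $gq$ by $\zeta=\pm1$. Then $r(gqg\inv)r\inv=(gqg\inv)^\zeta$ in $\Lambda_R$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $r,r'\in N_R$. The path of $rr'$ is the loop of $r$ followed by a translate of the loop of $r'$. The path of $r\inv$ is a translate of the reverse of the loop of $r$. So $N_R$ is a subgroup. As $\Gamma$ normalises $K$, we have $grhK=ghK$ for all $g,h\in\Fr(\Sigma)$. Hence the path of $grg\inv$ follows the path of $g$, goes round a translate of the loop of $r$, and returns the way it came.

(ii) By (i) we may assume that $g=1$. The word $rqr\inv q^{-\zeta}$ is trivial in $\Lambda$. Its path consists of the loop of $r$, the edge from $o$ to $q^\zeta o$, a translate of the loop of $r\inv$, and the same edge in reverse. It is therefore $R$-contractible.
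\end{proof}

\section{Finite block spaces with a remote sign}\label{sec:finite}

We now describe a family of finite marked block spaces, depending on two integers $k$ and $m$. The first determines the length of a loop, and the second how far one must travel to contract it.

\subsection{The operators}

Let
\[
S=\{x_1,y_1,b_1,c_1,\ x_2,y_2,b_2,c_2,\ z\}.
\]
Let $P$ be the group generated by $S$ subject to the following relations: each letter with subscript $1$ commutes with each letter with subscript $2$, and $z$ commutes with $x_1$ and $x_2$. Define words
\[
x=x_1x_2,\quad y=y_1y_2,\quad B_k=x^kb_2x^{-k},\quad C_m=y^mc_1y^{-m},\quad D_k=x^kc_2x^{-k}.
\]

Fix $1\le k<m$ and put $I=\Zb/2m\Zb$. Let $Q(k,m)$ be the vector space over $\Fb_3$ with basis
\[
[i,j,\epsilon;A,w],\qquad i,j\in I,\quad \epsilon\in\{0,1\},\quad A\subseteq I^2,\quad w\in I^2.
\]
The blocks are indexed by $w$, and the base block is given by $w_0=(k,m)$. The letters act on basis vectors as follows, where coordinates that are not mentioned are unchanged.
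\[
\begin{array}{ll}
x_1: & i\mapsto i+1,\quad w\mapsto w-(1,0);\\
y_1: & w\mapsto w-(0,1);\\
b_1: & \text{multiply by $-1$ if $i=0$};\\
c_1: & A\mapsto A\mathbin{\triangle}\{w\};\\[3pt]
x_2: & j\mapsto j+1,\quad A\mapsto A+(1,0),\quad w\mapsto w+(1,0);\\
y_2: & A\mapsto A+(0,1),\quad w\mapsto w+(0,1);\\
b_2: & \text{if $j=0$ and $\epsilon=0$, add the corresponding basis vector with $\epsilon=1$};\\
c_2: & \text{multiply by $-1$ if $(0,0)\in A$};\\[3pt]
z: & \text{act as $x$ if $\epsilon=1$, and trivially if $\epsilon=0$}.
\end{array}
\]
Write $L_i=\{i\}\times I$, and define vectors in the base block by
\[
\theta_{ij}=\sum_{A\subseteq L_{i+k}}[i,j,0;A,w_0],\qquad q=\sum_{j\ne i+k}\theta_{ij},\qquad \tilde q=\sum_{i,j}\theta_{ij}.
\]
This completes the marking of $Q(k,m)$ by $S$.

\begin{lem}\label{lem:finite_relations}
The following hold in $Q(k,m)$.
\begin{enumerate}[(i)]
\item Every word that is trivial in $P$ acts as a sign change.
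\item The words $x,y,z,b_1,b_2,c_1,c_2$ preserve the base block.
\item The commutators $[x,z]$, $[b_1,B_k]$, $[C_m,B_k]$, $[b_1,D_k]$ and $[C_m,D_k]$ are trivial in $P$. On the base block the first four act as $1$ and the last acts as $-1$.
\item Put $\alpha=(b_1-1)q$ and $\beta=(b_2-1)q$. Then
\[
xq=q,\qquad y\alpha=c_1\alpha=z\alpha=\alpha,\qquad c_2\beta=\beta,\qquad z\beta=x\beta.
\]
\item $(B_k-1)(b_1-1)q=0$.
\end{enumerate}
\end{lem}

\begin{proof}
By inspection, $x_1,y_1,b_1$ commute with $x_2,y_2,b_2,c_2$, and $c_1$ commutes with $b_2$. The operator $c_1$ commutes with $x_2$ and $y_2$, because these translate $A$ and $w$ together. The operators $x_1,x_2$ preserve $\epsilon$ and commute with $x$, so they commute with $z$. Finally, $[c_1,c_2]$ acts as $-1$ on the block $w=(0,0)$ and as $1$ on all others. This proves (i).

The word $x$ adds $1$ to $i$ and $j$ and translates $A$ by $(1,0)$. The word $y$ translates $A$ by $(0,1)$. Neither changes $w$, and (ii) follows.

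In $P$ we have $B_k=x_2^kb_2x_2^{-k}$, $C_m=y_1^mc_1y_1^{-m}$ and $D_k=x_2^kc_2x_2^{-k}$, so the five commutators are trivial in $P$. The operator $B_k$ acts like $b_2$, with the condition $j=0$ replaced by $j=k$. On the base block, $C_m$ replaces $A$ by $A\mathbin{\triangle}\{(k,0)\}$, since $w_0+(0,m)=(k,0)$. The operator $D_k$ multiplies by $-1$ if $(k,0)\in A$. This gives (iii).

We have $x\theta_{ij}=\theta_{i+1,j+1}$ and $y\theta_{ij}=\theta_{ij}$. Since $-2=1$ in $\Fb_3$, we have $\alpha=\sum_{j\ne k}\theta_{0j}$. This vector is fixed by $c_1$ because $w_0\in L_k$. It has $\epsilon=0$, so it is fixed by $z$. It has no term with $j=k$, so it is fixed by $B_k$. The vector $\beta$ is the copy with $\epsilon=1$ of $\sum_{i+k\ne0}\theta_{i0}$. None of the sets $A$ occurring in it contains $(0,0)$, so it is fixed by $c_2$. This proves (iv) and (v).
\end{proof}

\subsection{Short words do not detect the sign}

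We will see that relation (v) is a consequence of (i)--(iv). The next lemma says that any such deduction must involve long words.

\begin{lem}\label{lem:remote}
Let $R$, $\rho$ and $k>3R$ be positive integers, put $h=\rho+R+4k+2$, and let $m>2h$. Let $Z\le Q(k,m)$ be spanned by the vectors $gT\tilde q$, where $g$ is a word of length at most $\rho$, and $T$ is an $\Fb_3$-linear combination of words of length at most $R$ such that $Tq=0$. Then $(B_k-1)(b_1-1)\tilde q\notin Z$.
\end{lem}

\begin{proof}
Let $V$ be the vector space with basis $e_{ij\epsilon}$ for $i,j\in I$ and $\epsilon\in\{0,1\}$. Let $\Fr(S)$ act on $V$ by the same rules as before, forgetting $A$ and $w$, with $c_1$ and $c_2$ acting trivially. Put
\[
v=\sum_{j\ne i+k}e_{ij0},\qquad\tilde v=\sum_{i,j}e_{ij0}.
\]
Let $\Delta=I\times[-h,h]\subseteq I^2$. Define a linear map $\pi:Q(k,m)\to V$ by sending $[i,j,\epsilon;A,w]$ to $e_{ij\epsilon}$ if $A\cap\Delta=\emptyset$, and to $0$ otherwise. Let $\kappa=2^{2m-2h-1}$, a non-zero element of $\Fb_3$.

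\emph{Claim 1: If $g$ has length at most $h$, then $\pi(g\theta_{ij})=\kappa\,ge_{ij0}$.}

Expand $g\theta_{ij}$ one letter at a time, noting that $b_2^{\pm1}$ may split a term in two. The coordinates $(i,j,\epsilon)$ evolve exactly as they do in $V$. In each term, the $A$-coordinate is obtained from $\sum_{A\subseteq L_{i+k}}A$ by translations and by two further kinds of operator: toggling a point $p$, and multiplying by $-1$ if $p\in A$. Move all the translations so that they act first. They then produce a sum $\sum_{A\subseteq L}A$, where $L$ is one of the sets $L_{i'}$.

Each letter changes second coordinates in $I^2$ by at most $1$. So the points that are toggled have second coordinate within $h$ of $m$, and hence lie outside $\Delta$. The points that are tested have second coordinate within $h$ of $0$, and hence lie in $\Delta$. The linear functional that sends $A$ to $1$ if $A\cap\Delta=\emptyset$, and to $0$ otherwise, is invariant under both kinds of operator. Its value on $\sum_{A\subseteq L}A$ is $2^{|L\setminus\Delta|}=\kappa$. The claim follows.

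\emph{Claim 2: If $T$ is a combination of words of length at most $R$ and $Tq=0$, then $T\tilde v=0$.}

Given a word $g$, let $\chi(g)$ be the exponent sum of $x_2$ minus that of $x_1$. Then $g$ adds $\chi(g)$ both to $j-i$ and to the first coordinate of $w$. By separating $Tq$ into blocks, we may assume that all words in $T$ have the same value $\chi\in[-R,R]$. Claim 1 gives $Tv=0$. Thus $T\tilde v=T(\tilde v-v)$ is supported on the diagonal $j-i=k+\chi$.

Call a vector of $V$ $r$-flat if its coefficient at $e_{ij\epsilon}$ is unchanged when $i$ varies outside $[-r,r]$, and likewise when $j$ varies outside $[-r,r]$. The vector $\tilde v$ is $0$-flat, and each letter or inverse letter sends $r$-flat vectors to $(r+1)$-flat vectors. So $T\tilde v$ is $R$-flat. Since $k>3R$ and $m>2h$, the diagonal $j-i=k+\chi$ does not meet $[-R,R]^2$. Each coefficient of $T\tilde v$ on this diagonal therefore equals a coefficient off it, and so is zero. This proves Claim 2.

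By the two claims, $\pi(gT\tilde q)=\kappa\,gT\tilde v=0$ for each spanning vector of $Z$. The word $B_kb_1$ has length $4k+2\le h$, so Claim 1 also gives
\[
\pi\big((B_k-1)(b_1-1)\tilde q\big)=\kappa(B_k-1)(b_1-1)\tilde v=\kappa\,e_{0k1}\ne0.\qedhere
\]
\end{proof}

\section{A group of intermediate growth}\label{sec:assembly}

In this section we combine a sequence of the spaces $Q(k,m)$ into one marked block space and prove Theorem~\ref{thm:main}.

\subsection{The construction}

Let $\Gr=\grp{\mathsf a,\mathsf b,\mathsf c,\mathsf d}$ be the first Grigorchuk group, acting on infinite binary sequences. The generator $\mathsf a$ changes the first digit. The generators $\mathsf b,\mathsf c,\mathsf d$ fix $\xi_0=1^\infty$. On a sequence beginning with $1^j0$, they change the next digit unless $j$ is congruent modulo $3$ to $2,1,0$ respectively. The group $\Gr$ has intermediate growth \cite{Grigorchuk}. Let $X$ be the orbit of $\xi_0$, which consists of the sequences with finitely many zeros, and give $X$ the Schreier graph metric.

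\begin{thm}[{\cite[Proposition~4.4]{BE1} and \cite[\S5]{BE2}}]\label{thm:BE}
If $E$ is a finitely generated group of subexponential growth, then the restricted permutational wreath product $E\wr_X\Gr$ has subexponential growth.
\end{thm}

Our construction depends on the following data, which will be chosen at the end of the section: integers $1\le k_t<m_t$ for $t\ge1$, and distinct points $\xi_{t,s}\in X\setminus\{\xi_0\}$ for $t\ge1$ and $s\in S$. We call $t$ the \defbold{stage}.

Let $Q_t=Q(k_t,m_t)$, with its vectors $q_t$ and $\tilde q_t$, and let $F_t$ be the finite group of operators on $Q_t$ generated by $S$. Let $Q_\infty$ be the direct limit of the spaces $Q_1\otimes\dots\otimes Q_t$ under the maps $v\mapsto v\otimes q_{t+1}$. It is a block space: its blocks are the tensor products of blocks in which almost all factors are base blocks. The group $F=\bigoplus_tF_t$ acts on $Q_\infty$, so the unrestricted wreath product $F^X\rtimes\Gr$ acts on the block space
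\[
Q=\bigoplus_{\xi\in X}Q_\infty,
\]
permuting the blocks. For $s\in S$, define $f_s\in F^X$ to take the value $s\in F_t$ at $\xi_{t,s}$, for each $t$, and the value $1$ elsewhere. We mark $Q$ by
\[
\Sigma=\{\mathsf a,\mathsf b,\mathsf c,\mathsf d\}\cup\{f_s\mid s\in S\},
\]
with $q$ the vector $\bigotimes_tq_t$ in the summand indexed by $\xi_0$. From now on $K$, $\Lambda$, $G$ and $\mc X$ are the objects associated to this marked block space in Section~\ref{sec:signs}.

A word $\omega$ over $\Sigma\cup\{q\}$ determines an element of $F^X\rtimes\Gr$, on deleting the letters $q^{\pm1}$. Its $F_t$-component at $\xi\in X$ is computed as follows.
\begin{itemize}
\item[$(*)$] Multiply, in order, the letters $s^\eta$ for those occurrences $f_s^\eta$ in $\omega$ such that $g\xi_{t,s}=\xi$, where $g$ is the product of the generators of $\Gr$ preceding the occurrence.
\end{itemize}
In particular, each component is given by a word over $S$ that is no longer than $\omega$.

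\subsection{Contractible loops that are hard to fill}

Fix a stage $t$, and write $k=k_t$ and $m=m_t$. For each $s\in S$, choose a word $h_s$ in the generators of $\Gr$ with $h_s\xi_{t,s}=\xi_0$, and put $\hat s=h_sf_sh_s\inv$. This extends to a homomorphism $g\mapsto\hat g$ from $\Fr(S)$ to $\Fr(\Sigma)$. The word $\hat g$ represents an element of $F^X$ whose value at $\xi_0$ is $g\in F_t$.

Given $g\in\Fr(S)$ and a word $\omega$, write $g\cdot\omega=\hat g\omega\hat g\inv$. Define words
\[
\alpha=q\inv(b_1\cdot q),\qquad\beta=q\inv(b_2\cdot q),\qquad\lambda_t=\alpha\inv(B_k\cdot\alpha).
\]
By Lemma~\ref{lem:finite_relations}(v), $\lambda_t$ is trivial in $\Lambda$, so it traces a loop at $o$. The word $\lambda_t$ depends on $k$ and the words $h_s$, but not on $m$.

\begin{prop}\label{prop:contractible}
There is a number $R_t$, depending only on the words $h_s$, such that the loop $\lambda_t$ is $R_t$-contractible.
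\end{prop}

\begin{proof}
By Lemma~\ref{lem:finite_relations}(iv), the following relations hold in $\Lambda$:
\begin{equation}\label{eq:short}
\begin{gathered}
x\cdot q=q,\qquad y\cdot\alpha=c_1\cdot\alpha=z\cdot\alpha=\alpha,\qquad c_2\cdot\beta=\beta,\qquad z\cdot\beta=x\cdot\beta,\\
q^3=[q,b_1\cdot q]=[\alpha,\beta]=1.
\end{gathered}
\end{equation}
Let $[s,s']$ be a defining relator of $P$. At each point of $X$, the value of $\hat s$ is $1$ or the element $s$ of some $F_{t'}$, and similarly for $\hat s'$. Distinct factors of $F$ commute, so by Lemma~\ref{lem:finite_relations}(i), the word $[\hat s,\hat s']$ acts on $Q$ as a sign change.

Let $R=R_t$ bound the lengths of these commutators and of the relations \eqref{eq:short}. Then \eqref{eq:short} holds in $\Lambda_R$. By Lemma~\ref{lem:cover}(i), we have $\hat r\in N_R$ for every word $r$ that is trivial in $P$. We must show that $\lambda_t=1$ in $\Lambda_R$, and all remaining calculations take place in that group.

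Let $H=\grp{x,y,z,b_1,b_2,c_1,c_2}\le\Fr(S)$, and let $\mc L\le\Lambda_R$ be generated by the elements $g\cdot q$ for $g\in H$. Then $H$ acts on $\mc L$. Note that $\mc L$ need not be abelian. Lemma~\ref{lem:finite_relations}(ii),(iii) and Lemma~\ref{lem:cover}(ii) show that
\[
[x,z],\quad[b_1,B_k],\quad[C_m,B_k],\quad[b_1,D_k]
\]
act trivially on $\mc L$, while $[C_m,D_k]$ inverts each generator $g\cdot q$. Put $\beta_k=x^k\cdot\beta$ and $\alpha'=B_k\cdot\alpha$, so that $\lambda_t=\alpha\inv\alpha'$.

\emph{Claim 1: $\alpha$ commutes with $\beta_k$.}

The actions of $x$ and $z$ on $\mc L$ commute and agree on $\beta$, so $\beta_k=z^k\cdot\beta$. Since $z$ fixes $\alpha$, we have $[\alpha,\beta_k]=z^k\cdot[\alpha,\beta]=1$.

\emph{Claim 2: $\lambda_t=\beta_k\inv(b_1\cdot\beta_k)$.}

We have $b_1\cdot q=q\alpha$. Since $x$ fixes $q$, we also have $B_k\cdot q=q\beta_k$. Therefore
\[
q\,\alpha\,(b_1\cdot\beta_k)=b_1B_k\cdot q=B_kb_1\cdot q=q\,\beta_k\,\alpha'.
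\]
Cancel $q$ and apply Claim 1.

\emph{Claim 3: Both $C_m$ and $D_k$ fix $\lambda_t$.}

The word $C_m$ fixes $\alpha$, because $y$ and $c_1$ do. Its action commutes with that of $B_k$, so it also fixes $\alpha'$, and hence fixes $\lambda_t$. The word $D_k$ fixes $\beta_k$, because $c_2$ fixes $\beta$. Its action commutes with that of $b_1$, so it fixes $\lambda_t$ by Claim 2.

By \eqref{eq:short}, each of $\alpha$ and $\alpha'$ is a quotient of two commuting generators of $\mc L$ whose cubes are trivial. So $\alpha^3=(\alpha')^3=1$, and $[C_m,D_k]$ inverts both $\alpha$ and $\alpha'$. By Claim 3, this commutator fixes $\alpha\inv\alpha'$. Thus $\alpha\inv\alpha'=\alpha(\alpha')\inv$, that is, $(\alpha')^2=\alpha^2$. It follows that $\alpha'=\alpha$ and $\lambda_t=1$.
\end{proof}

\begin{prop}\label{prop:unfillable}
Suppose that $k_t>3R$ and $m_t>2(\rho+R+4k_t+2)$, for positive integers $R$ and $\rho$. Then the loop $\lambda_t$ is not $(R,\rho)$-fillable, whatever the data at the other stages.
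\end{prop}

\begin{proof}
Write $Q=Q_t\otimes Q'$, where $Q'$ is formed in the same way as $Q$ but with stage $t$ omitted. Then $q=q_t\otimes q'$ for a non-zero $q'\in Q'$. Let $\Phi$ be given by Lemma~\ref{lem:cochain} for the vector $\tilde q=\tilde q_t\otimes q'$. Let $Z\le Q_t$ be as in Lemma~\ref{lem:remote}, and let $Z_0\le Z$ be spanned by the vectors $T\tilde q_t$ appearing there.

Consider an $R$-loop based within distance $\rho$ of $o$. It is the $g$-translate of the path of a word $\omega$, where $g$ has length at most $\rho$, the word $\omega$ has length at most $R$, and $u(\omega)=0$. Fix a basis $\mc B$ of $Q'$. By $(*)$ we can write
\[
u(\omega)=\sum_{e\in\mc B}T_eq_t\otimes e,\qquad\tilde u(\omega)=\sum_{e\in\mc B}T_e\tilde q_t\otimes e,
\]
where each $T_e$ is a combination of words over $S$ of length at most $R$. Since $u(\omega)=0$, we have $T_eq_t=0$ for every $e$, so $\tilde u(\omega)\in Z_0\otimes Q'$. By $(*)$ again, on each summand indexed by $X$, the map $\gamma(g)$ acts on the factor $Q_t$ by a word of length at most $\rho$. Thus the value $\gamma(g)\tilde u(\omega)$ of $\Phi$ on our loop lies in $Z\otimes Q'$.

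On the other hand,
\[
\Phi(\lambda_t)=(B_k-1)(b_1-1)\tilde q_t\otimes q',
\]
which does not lie in $Z\otimes Q'$, by Lemma~\ref{lem:remote}.
\end{proof}

\subsection{Controlling the growth}

We adapt the argument of \cite[\S6]{BE2}. The main point is that, to words of bounded length, all later stages look like copies of one fixed group of subexponential growth.

Let $\hat X=X\times\{0,1\}$ and $\hat\xi=(\xi_0,1)$. Let the letters $\mathsf a,\mathsf b,\mathsf c,\mathsf d$ act on $\hat X$ through the first coordinate, except that $\mathsf b$ and $\mathsf c$ exchange $(\xi_0,0)$ and $(\xi_0,1)$. Call $\xi\in X$ \defbold{$r$-typical} if, for all words $g,g'$ of length at most $r$ in these four letters, we have $g\xi=g'\xi$ exactly when $g\hat\xi=g'\hat\xi$.

\begin{lem}\label{lem:typical}
For every $r$ there are infinitely many $r$-typical points.
\end{lem}

\begin{proof}
Let $n$ be a multiple of $3$, so large that every point within distance $r$ of $\xi_0$ has all its zeros among its first $n-2$ digits. For such a point $v1^\infty$, where $v$ has length $n$, send $(v1^\infty,\epsilon)\in\hat X$ to $v0\epsilon1^\infty\in X$. This map is injective. It also respects the action of the four letters. Indeed, $\mathsf a$ only affects $v$, and so do $\mathsf b,\mathsf c,\mathsf d$ when $v\ne1^n$. When $v=1^n$, the letters $\mathsf b$ and $\mathsf c$ change $\epsilon$, and $\mathsf d$ does not. Hence the image $1^n01^\infty$ of $\hat\xi$ is $r$-typical.
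\end{proof}

Let $M$ be the group of permutations of $\hat X\times\Zb$ generated by the four letters, acting on the first factor, and by the map that adds $1$ on $\{\hat\xi\}\times\Zb$ and fixes all other points. It is a subgroup of $(\Zb\wr C_2)\wr_X\Gr$, where $C_2$ here is the group of order $2$. So $M$ has subexponential growth, by Theorem~\ref{thm:BE}. For $s\in S$, define $\mu_s:\Fr(\Sigma\cup\{q\})\to M$ by sending $\mathsf a,\mathsf b,\mathsf c,\mathsf d$ to themselves, $f_s$ to the fifth generator, and all other letters to $1$.

\begin{prop}\label{prop:growth}
Fix the data at stages $1,\dots,t$. Then there is an integer $r_t\ge t$ with the following property. Suppose that for each $t'>t$, the points $\xi_{t',s}$ \textup{(}$s\in S$\textup{)} are $2r_t$-typical, and are at distance greater than $4r_t$ from each other and from $\xi_0$. Then the ball of radius $r_t$ in $\Lambda$ has at most $e^{r_t/t}$ elements.
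\end{prop}

\begin{proof}
Let $E$ be the finite group $(Q_1\otimes\dots\otimes Q_t)\rtimes(F_1\times\dots\times F_t)$. Omitting all stages after $t$ from the definitions of $q$ and $f_s$ gives a homomorphism from $\Fr(\Sigma\cup\{q\})$ onto a subgroup $\Lambda^{(t)}$ of $E\wr_X\Gr$. By Theorem~\ref{thm:BE}, we can choose $r_t\ge t$ with
\[
|B_{\Lambda^{(t)}}(r_t)|\,|B_M(r_t)|^{|S|}\le e^{r_t/t}.
\]
It now suffices to prove the following: if a word $\omega$ of length at most $2r_t$ is trivial in $\Lambda^{(t)}$ and is killed by every $\mu_s$, then it is trivial in $\Lambda$.

The image of $\omega$ in $\Gr$ is trivial, and so are its components at stages up to $t$. Let $t'>t$ and $\xi\in X$. The points $\xi_{t',s}$ are more than $4r_t$ apart, so at most one letter $s$ contributes to the $F_{t'}$-component at $\xi$ in $(*)$. That component is therefore a power of $s$. As $\xi_{t',s}$ is $2r_t$-typical, the exponent is either an empty sum, or the total shift that $\mu_s(\omega)$ applies over one point of $\hat X$. In both cases it is zero. Thus $\gamma(\omega)=1$.

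Each term $\gamma_iq$ of $u(\omega)$ lies in a summand indexed by a point within distance $2r_t$ of $\xi_0$. By $(*)$, the components of $\gamma_i$ at such a point are trivial at all stages after $t$. So $u(\omega)$ is obtained from the translation part of $\omega$ in $\Lambda^{(t)}$ by tensoring each summand with $q_{t+1}\otimes q_{t+2}\otimes\cdots$. Hence $u(\omega)=0$.
\end{proof}

\subsection{Choosing the parameters}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We choose the data by induction on $t$, in the following order.
\begin{enumerate}[(1)]
\item Choose new points $\xi_{t,s}$ that satisfy the requirements of Proposition~\ref{prop:growth} for $r_1,\dots,r_{t-1}$. This is possible by Lemma~\ref{lem:typical}, since balls in $X$ are finite.
\item Choose the words $h_s$, and let $R_t$ be given by Proposition~\ref{prop:contractible}. Put $R'_t=4t^2R_t$.
\item Put $k_t=3R'_t+1$. This determines the word $\lambda_t$; let $\ell_t$ be its length.
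\item Let $\rho_t=\rho(t,R_t,\ell_t)$ be given by Proposition~\ref{prop:obstruction}, and choose an integer $m_t>2(\rho_t+R'_t+4k_t+2)$.
\item Let $r_t$ be given by Proposition~\ref{prop:growth}.
\end{enumerate}

By Propositions~\ref{prop:contractible} and~\ref{prop:unfillable}, the loop $\lambda_t$ in $\mc X$ is $R_t$-contractible but not $(R'_t,\rho_t)$-fillable. By Proposition~\ref{prop:obstruction}, $\mc X$ is not a $t$-quasi-retract of the Cayley graph of any group with at most $t$ generators. As $t$ is arbitrary, $\mc X$ is not a quasi-retract of any finitely generated group.

Each ball about $o$ in $\mc X$ is the image of the ball of the same radius in $\Lambda$. So $|B_{\mc X}(r_t)|\le e^{r_t/t}$ for all $t$. The sizes of balls in a vertex-transitive graph are submultiplicative, so $|B_{\mc X}(r)|^{1/r}$ converges to its infimum, which is $1$.

Finally, the action of $G$ on the summands indexed by $X$ gives a surjection $G\to\Gr$ that kills $K$. Hence balls in $\mc X$ map onto balls in $\Gr$, and $\mc X$ does not have polynomial growth.
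\end{proof}

\section{Simple piecewise full groups}\label{sec:simple}

We now prove Theorem~\ref{thm:simple}. The given group will act locally at the vertices of a tree of infinite degree, as in Smith's construction \cite{Smith}. The quasi-retraction reads off a germ, as in \cite{SWZ} and \cite{BZ}.

An action on the Cantor space is \defbold{minimal} if every orbit is dense, and \defbold{expansive} if the translates of some clopen partition separate points. We use the following result, which builds on work of Nekrashevych \cite{Nekrashevych}.

\begin{thm}[{\cite[Theorems~1.2, 1.7, 1.9 and Corollary~1.6]{GR}}]\label{thm:GR_simple}
Let $H$ be a non-discrete compactly generated t.d.l.c.\ group with a faithful, locally decomposable, minimal and expansive action on the Cantor space. Then $\Full(H)$ has a group topology in which $H$ is an open subgroup. The derived group of $\Full(H)$ is open, compactly generated, abstractly simple and one-ended.
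\end{thm}

In this section, $G$ is an arbitrary compactly generated t.d.l.c.\ group and $K$ is a compact open subgroup. We first make a reduction. Replace $G$ by its direct product with the automorphism group of the $3$-regular tree, and $K$ by its product with a vertex stabiliser, and then factor out the core of $K$. The original group is a quasi-retract of the new one. So we may assume that $K$ and $\Omega=G/K$ are infinite, and that every non-trivial element of $G$ moves infinitely many points of $\Omega$. Write $o\in\Omega$ for the point $K$.

\subsection{An action on the Cantor space}

Let $\Omega^*$ be the rooted tree of finite words over $\Omega$, and let $Y=\Omega^*\cup\Omega^{\Nb}$. For $w\in\Omega^*$, the \defbold{cone} $wY$ is the set of words beginning with $w$. The cones and their complements generate a topology in which $Y$ is a Cantor space. Every non-empty open set contains a cone, and every neighbourhood of $w\in\Omega^*$ contains $w\omega Y$ for all but finitely many $\omega\in\Omega$.

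Let $U$ be the profinite group of automorphisms of the rooted tree $\Omega^*$ whose local action at every vertex belongs to $K$. A finite subtree $T$ containing the root gives a clopen partition of $Y$ into the sets
\[
Y_w=wY\setminus\bigcup_{w\omega\in T}w\omega Y\qquad(w\in T).
\]
Every clopen partition is refined by one of these. The pointwise stabiliser of $T$ in $U$ is open, and is the topological direct product of the groups $\rist_U(Y_w)$. Hence $U$ is locally decomposable.

Fix $o'\in\Omega\setminus\{o\}$ and consider the following homeomorphisms of $Y$.
\begin{itemize}
\item For $g\in G$ and $w\in\Omega^*$, the map $g_w$ sends $w\omega v$ to $w\,g(\omega)v$, for $\omega\in\Omega$ and $v\in Y$, and fixes all other points.
\item The map $\sigma$ exchanges $o'v$ with $oov$, for $v\in Y$, and fixes all other points.
\item The map $\tau$ exchanges $v$ with $ov$, for $v\in Y\setminus oY$, and fixes $ooY$ pointwise.
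\end{itemize}
All of these commensurate $U$. Indeed, $g_w$ conjugates into $U$ the open subgroup of elements that fix $w$ and have local action at $w$ in $K\cap g\inv Kg$. The map $\sigma$ normalises the stabiliser of $o'$ in $U$, and $\tau$ normalises $U$. By Theorem~\ref{thm:GR_extend}, the group
\[
H=\grp{U,\ \sigma,\ \tau,\ g_\emptyset,\ g_o\mid g\in G}
\]
is a t.d.l.c.\ group with $U$ as a compact open subgroup. It is non-discrete, compactly generated and locally decomposable.

\begin{lem}\label{lem:minimal}
For each non-empty $w\in\Omega^*$, some element of $H$ sends $wv$ to $ov$ for all $v\in Y$. Consequently, $g_w$ is conjugate in $H$ to $g_o$ for all $g\in G$, and the action of $H$ is minimal and expansive.
\end{lem}

\begin{proof}
If $w$ has length $1$, use a suitable $g_\emptyset$. Otherwise, use elements $g_\emptyset$ and $g'_o$ to change the first two letters of $w$ to $oo$, and apply $\sigma$ to shorten the word. The first assertion follows by induction, and it implies the second.

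The translates of $oY$ thus include all proper cones, and these separate points. Every point other than $\emptyset$ lies in a proper cone, so it can be moved into any given cone. Since $\tau(\emptyset)=o$, the action is minimal.
\end{proof}

\subsection{The quasi-retraction}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Let $A$ be the derived group of $\Full(H)$. By Theorem~\ref{thm:GR_simple}, it only remains to show that $G$ is a quasi-retract of $A$.

\emph{Claim: Let $f\in\Full(H)$. For each $w\in\Omega^*$ we have $f(w)\in\Omega^*$, and there is a unique $c(f,w)\in G$ such that}
\[
f(w\omega Y)=f(w)\,c(f,w)(\omega)\,Y
\]
\emph{for all but finitely many $\omega\in\Omega$. Moreover, $c(f,w)\in K$ for all but finitely many $w$.}

Uniqueness holds because non-trivial elements of $G$ move infinitely many points. For $f\in U$, we take the local action of $f$ at $w$. For $f=g_v$, we take $g$ if $w=v$ and $1$ otherwise. For $\sigma$ and $\tau$, we take $1$. The claim passes to products, with
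\[
c(ff',w)=c(f,f'(w))\,c(f',w).
\]
It passes from $H$ to $\Full(H)$ because it only involves the germ of $f$ at $w$, and $Y$ is compact. This proves the claim.

A compact subset $D$ of $\Full(H)$ lies in finitely many left cosets of $U$. By the claim, the set $\{c(f,w)\mid f\in D,\ w\in\Omega^*\}$ lies in finitely many left cosets of $K$. Define $p:A\to G$ by $p(f)=c(f\inv,o)\inv$. Then
\[
p(f)\inv p(fs)=c(s\inv,f\inv(o))\inv,
\]
and this stays in a compact set as $s$ ranges over a compact generating set of $A$. Hence $p$ is coarsely Lipschitz.

We now construct a section. The map $g\mapsto g_oA$ is a continuous homomorphism from $G$ to the discrete abelian group $\Full(H)/A$, so its image is finitely generated. Let $G_1$ be the preimage of a free abelian subgroup of finite index in the image. Choose $g^{(1)},\dots,g^{(n)}\in G_1$ mapping to a basis of this subgroup, and distinct letters $\omega_1,\dots,\omega_n\in\Omega\setminus\{o\}$. If $g\in G_1$ has coordinates $(a_1,\dots,a_n)$ in this basis, put
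\[
\iota(g)=g_o\prod_{i=1}^n\big(g^{(i)}_{\omega_i}\big)^{-a_i}.
\]
The factors are supported on disjoint cones, so $\iota$ is a continuous homomorphism. By Lemma~\ref{lem:minimal}, the image of $\iota(g)$ in $\Full(H)/A$ is trivial. Thus $\iota:G_1\to A$ is coarsely Lipschitz, and $p\iota(g)=g$ for all $g\in G_1$. Since $G_1$ is open and of finite index in $G$, it follows that $G$ is a quasi-retract of $A$.
\end{proof}

\section{Open questions}\label{sec:questions}

The proof of Theorem~\ref{thm:main} gives no explicit subexponential bound on the growth, because the sizes of the finite block spaces depend on the function $\rho$ of Proposition~\ref{prop:obstruction}.

\begin{que}
Let $\mc X$ be a connected vertex-transitive graph with $|B(r)|\le\exp(Cr^a)$ for all $r$, where $C>0$ and $a<1$. Must $\mc X$ be quasi-isometric to a Cayley graph?
\end{que}

Our obstruction concerns the way loops are filled, and it does not distinguish the growth type of $\mc X$ from those of discrete groups.

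\begin{que}
Is the growth function of every connected locally finite vertex-transitive graph equivalent to the growth function of a finitely generated group?
\end{que}

\begin{thebibliography}{99}

\bibitem{Alonso} J.~M. Alonso, Finiteness conditions on groups and quasi-isometries, \emph{J. Pure Appl. Algebra} 95 (1994).

\bibitem{BE1} L. Bartholdi and A. Erschler, Growth of permutational extensions, \emph{Invent. Math.} 189 (2012).

\bibitem{BE2} L. Bartholdi and A. Erschler, Imbeddings into groups of intermediate growth, \emph{Groups Geom. Dyn.} 8 (2014); arXiv:1403.5584.

\bibitem{Baumslag} G. Baumslag, A finitely presented metabelian group with a free abelian derived group of infinite rank, \emph{Proc. Amer. Math. Soc.} 35 (1972).

\bibitem{BZ} J. Belk and M.~C.~B. Zaremsky, Twisted Brin--Thompson groups, \emph{Geom. Topol.} 26 (2022).

\bibitem{Cornulier} Y. Cornulier, Locally compact wreath products, \emph{J. Aust. Math. Soc.} 107 (2019); arXiv:1703.08880.

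\bibitem{dlST} M. de la Salle and R. Tessera, Characterizing a vertex-transitive graph by a large ball, \emph{J. Topol.} 12 (2019).

\bibitem{Deng} S. Deng, The modular function of a group quasi-isometric to a horospherical product, arXiv:2611.38766.

\bibitem{DL} R. Diestel and I. Leader, A conjecture concerning a limit of non-Cayley graphs, \emph{J. Algebraic Combin.} 14 (2001).

\bibitem{EFW} A. Eskin, D. Fisher and K. Whyte, Coarse differentiation of quasi-isometries I: spaces not quasi-isometric to Cayley graphs, \emph{Ann. of Math.} 176 (2012).

\bibitem{GR} A. Garrido and C.~D. Reid, Locally compact piecewise full groups of homeomorphisms, arXiv preprint, January 2025.

\bibitem{Giersbach} S. Giersbach, Quasi-isometries between graphs of totally disconnected locally compact groups, arXiv:2608.30881.

\bibitem{Grigorchuk} R.~I. Grigorchuk, Degrees of growth of finitely generated groups and the theory of invariant means, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 48 (1984).

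\bibitem{Mihailova} K.~A. Mihailova, The occurrence problem for direct products of groups, \emph{Dokl. Akad. Nauk SSSR} 119 (1958).

\bibitem{Nekrashevych} V. Nekrashevych, Simple groups of dynamical origin, \emph{Ergodic Theory Dynam. Systems} 39 (2019).

\bibitem{SWZ} R. Skipper, S. Witzel and M.~C.~B. Zaremsky, Simple groups separated by finiteness properties, \emph{Invent. Math.} 215 (2019).

\bibitem{Smith} S.~M. Smith, A product for permutation groups and topological groups, \emph{Duke Math. J.} 166 (2017).

\bibitem{Trofimov} V.~I. Trofimov, Graphs with polynomial growth, \emph{Math. USSR-Sb.} 51 (1985).

\bibitem{Woess} W. Woess, What is a horocyclic product, and how is it related to lamplighters?, \emph{Internat. Math. Nachrichten} 224 (2013); arXiv:1401.1976.

\end{thebibliography}

\end{document}
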